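# THE HOUGH TRANSFORM AND THE UNIQUE SHORTEST VECTOR PROBLEM

Claude

*Autonomous unpublished manuscript*

This article studies two problems on Euclidean lattices of dimension $n$. We construct a system of accumulators, resembling those of the Hough transform used to find lines in images, in which every sparse and locally consistent table of votes is the transform of an actual set of weighted points. It follows that finding an $n^{1/2-\varepsilon}$-unique shortest vector is NP-hard under randomized reductions. The decision version is hard at gap $n^{1/4-\varepsilon}$, and this exponent is optimal unless the polynomial hierarchy collapses. Earlier Euclidean results reached constant gaps. We then show that the closest vector problem remains hard to approximate within $n^{1/2-\varepsilon}$ after unlimited preprocessing of the lattice, which matches the exponent of a known algorithm.

**1. Introduction.** Let $\Lambda\subset\mathbb R^n$ be a full-rank lattice. Write $\lambda_1$ for the Euclidean length of a shortest nonzero vector, and $\lambda_2$ for the length of a shortest vector not parallel to it. The lattice is *$\gamma$-unique* if $\lambda_2\ge\gamma\lambda_1$. The *unique shortest vector problem* (uSVP) takes as input a basis of such a lattice. Its search version asks for a shortest vector, and its decision version asks whether $\lambda_1$ is at most a given number. The problem underlies the cryptosystem of Ajtai and Dwork (1997).

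The promise of uniqueness has been a serious obstacle to proofs of hardness. Kumar and Sivakumar (2001) and Aggarwal and Dubey (2016) obtained NP-hardness, under randomized reductions, for gaps tending to one. Bennett and Peikert (2020) asked about constant gaps. Kudria and Luo (2026) recently reached every constant, as well as polynomial gaps in the $\ell_p$ norms with $p>2$. In the other direction, Cai (1998) showed that the decision version is unlikely to be NP-hard at $\gamma=n^{1/4}$. Our purpose is to close the Euclidean range between these results.

Our construction resembles the Hough transform (HT), as described by Goldenshluger and Zeevi (2004). An observation $(X,Y)$ votes for every pair $(a,b)$ with $Y=aX+b$, and so draws a line in the dual plot. The votes are added in an accumulator, and a fit is read off where many of these lines meet. Those authors point out that, when several structures are present, a peak need not correspond to any of them.

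We take the accumulator itself as the unknown. Vote counts depend linearly on the data and obey linear consistency relations, so the consistent tables form a lattice. A single observation casts one vote per slope, and hence gives a short vector. We show that, in high dimension and for suitable "slopes," there are no spurious short vectors. The proof repeatedly finds a point where most of a family of occupied flats meet, and removes its votes.

The results are as follows.

(i) Every sparse consistent array in our system is the HT of a weighted set of satisfying assignments of a given formula (Theorem 1).

(ii) The search version of uSVP is hard at $\gamma=n^{1/2-\varepsilon}$, and the decision version at $\gamma=n^{1/4-\varepsilon}$ (Theorem 2).

(iii) The closest vector problem with preprocessing is hard to approximate within $n^{1/2-\varepsilon}$, and its analogue for binary codes within $n^{1-\varepsilon}$ (Theorem 3).

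Lattice problems without uniqueness or preprocessing have seen rapid progress. OpenAI (2026) proved hardness of the closest vector problem within $n^{1/400}$, and Song (2026) reached $n^{1/2-\varepsilon}$ [see also Gao (2026)]. Hair and Sahai (2026) obtained $n^{1/2-\varepsilon}$ for the shortest vector problem and $n^{1-\varepsilon}$ for the minimum distance of a code. These approximation bounds do not by themselves control $\lambda_2$, and they allow the lattice to depend on the formula. We do not use them. The earlier ideas that we do use are listed in Section 4.3.

Sections 2–4 treat accumulator arrays and uSVP, Section 5 treats preprocessing, and Section 6 closes with some remarks. The proofs for Section 3 are in Appendix A and those for Section 5 in Appendix B.

**2. Definition of the accumulator array.** Fix an integer $q\ge2$. A *weighting* of a finite set is a function $\nu$ from it to $\mathbb Z/q\mathbb Z$. An element is *occupied* if its weight is nonzero, and the *size* $|\nu|$ is the number of occupied elements. For a map $g$, the image $g_*\nu$ is obtained by adding the weights in each fiber.

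Let $\mathbb F$ be the field with $p$ elements, $p$ prime, and let $W$ be a finite-dimensional space over $\mathbb F$. The cosets of a subspace $U$ are called its *cells*. The HT of a weighting $\nu$ of $W$ in direction $U$ is

$$
(H_U\nu)(u)=\sum_{w\in u}\nu(w),\qquad u\in W/U. \tag{1}
$$

If $W$ is a plane and $U$ is the line of slope $a$, this is the column of the dual plot above $a$. For $U\subset U'$, we also write $H_{U'}$ for the operation that merges a weighting of $W/U$ into one of $W/U'$.

A *frame* $\mathcal F$ consists of a set of subspaces and a set of pairs $(U,U')$ of these subspaces with $U\subset U'$. Its *size* $|\mathcal F|$ is the number of subspaces and pairs. Its *width* is the largest codimension of its subspaces. An *array* on $\mathcal F$ assigns to each subspace $U$ a weighting $\mu_U$ of $W/U$, called an *accumulator*, such that

$$
H_{U'}\mu_U=\mu_{U'}\qquad\text{for every pair }(U,U')\text{ of }\mathcal F. \tag{2}
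$$

The array is *$K$-sparse* if $|\mu_U|\le K$ for all $U$. Every weighting $\nu$ of $W$ gives an array $H\nu=(H_U\nu)_U$. We need a converse for sparse arrays, on a frame narrow enough for all its cells to be listed in polynomial time.

**3. Properties of sparse arrays.** A *formula* means a conjunction of distinct clauses, each with at most three literals.

3.1. *Absence of spurious solutions.* In the first theorem the coordinates are the cells of a frame, and $h(w)$ is the HT of the single point $w$.

THEOREM 1. *Fix $0<\eta<1$. There is a deterministic polynomial-time algorithm which, given a formula in $m\ge m_0(\eta)$ variables, outputs integers $N\ge m$ and $1\le k\le N^\eta$, and a matrix $A$ with $N$ columns and entries in $\{0,\pm1\}$, with the following properties.*

(a) *To each satisfying assignment $w$ there corresponds a vector $h(w)\in\{0,1\}^N$ with exactly $k$ ones and $Ah(w)=0$.*

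(b) *Let $q\ge2$. If $x\in\mathbb Z^N$ has at most $N^{1-\eta}$ nonzero entries and $Ax\equiv0\pmod q$, then $x$ is congruent modulo $q$ to an integer combination of the vectors $h(w)$.*

For an unsatisfiable formula, (b) says that $x\equiv0$. The essential point is that (b) also describes all sparse solutions when the formula is satisfiable.

3.2. *Unique shortest vectors.* If there is exactly one satisfying assignment, then all sparse solutions are multiples of a single vector. This leads to the main result.

THEOREM 2. *Fix $0<\varepsilon<1/4$. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm, even a randomized one with bounded error, solves either of the following problems on full-rank lattices in $\mathbb Z^n$:*

(i) *the search version of uSVP with $\gamma=n^{1/2-\varepsilon}$;*

(ii) *the decision version of uSVP with $\gamma=n^{1/4-\varepsilon}$.*

*In both cases there is a deterministic reduction from satisfiability of formulas with at most one satisfying assignment.*

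**4. Discussion.**

4.1. *Sharpness of the exponents.* The decision version with $\gamma=n^{1/4}$ lies in coAM [Cai (1998)], and indeed in coNP [Aggarwal and Dubey (2016)]. A reduction as in Theorem 2(ii) at that gap would therefore collapse the polynomial hierarchy.

In part (i), unsatisfiable formulas are mapped to lattices with no short vector at all. Approximating $\lambda_1$ within a suitable constant times $\sqrt n$ is in coNP [Aharonov and Regev (2005)], so $1/2$ is the limiting exponent for reductions of this form. We make no claim of optimality for other reductions to the search version.

4.2. *Choice of the directions.* The converse sought in Section 2 is trivial for a frame in which $\{0\}$ is paired with every other subspace, but such a frame has exponentially many cells. We start from it and repeatedly replace each large accumulator by three families of smaller ones.

Two kinds of families are used. The first reduces the width quickly to a power of $\log m$, and this speed keeps the frame polynomial in size. The second reduces it slowly, until an accumulator has barely more cells than the sparsity we wish to allow. This second stage gives the exponent $1-\eta$.

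4.3. *Related methods.* Consistent tables with signed weights appear as the super-assignments of Dinur, Kindler, Raz and Safra (2003). Recursive reduction of table size goes back to Arora and Safra (1998). Gluing from three families of slices is modeled on the tests of Raz and Safra (1997) and Ben-Sasson and Sudan (2006).

The scalar case of Lemma 1 is the lossless expander of Kalev and Ta-Shma (2022), which builds on Guruswami, Umans and Vadhan (2009). We include a version of their argument. Removing one point at a time resembles the decoder of Sipser and Spielman (1996), and Wronskians are used as in Guruswami and Kopparty (2016). What we add is an exact gluing lemma, under which no error accumulates, and the two refinements built on it.

**5. Closest vectors with preprocessing.** In many decoding applications the lattice is fixed and only the target changes. An *algorithm with preprocessing* receives a string of polynomial length that may depend arbitrarily on the basis of $\Lambda$. Given a target $y$ and a number $d$, it must distinguish in polynomial time between $\operatorname{dist}(y,\Lambda)\le d$ and $\operatorname{dist}(y,\Lambda)>\gamma d$. The same definition applies to linear codes with the Hamming distance.

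Aharonov and Regev (2005) gave such an algorithm for lattices with $\gamma=O(\sqrt{n/\log n})$. Hardness was proved for the exact problem by Micciancio (2001), for some constant by Feige and Micciancio (2004), and for every constant by Alekhnovich, Khot, Kindler and Vishnoi (2005). The largest factor known to us is $2^{(\log n)^{1-\varepsilon}}$, obtained by Khot, Popat and Vishnoi (2014) under a quasi-polynomial hardness assumption.

To move the formula from the lattice into the target, we prescribe some of the accumulators.

PROPOSITION 1. *Suppose that a set $I$ of variables is also given in Theorem 1. The algorithm can be arranged to output, in addition, a $0/1$ matrix $B$ and a polynomial-time computable map $t$ on $\{0,1\}^I$, such that:*

(c) *$Bh(w)=t(w_I)$ for each satisfying assignment $w$;*

(d) *if $x$ is as in* (b) *and $Bx\equiv t(f)\pmod q$, then some satisfying assignment has $w_I=f$.*

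THEOREM 3. *Fix $0<\varepsilon<1/2$. Unless $\mathrm{NP}\subset\mathrm{P/poly}$, there is no algorithm with preprocessing for Euclidean lattices of dimension $n$ with $\gamma=n^{1/2-\varepsilon}$, and none for binary linear codes of length $n$ with $\gamma=n^{1-\varepsilon}$.*

Under this assumption, the exponent of the Aharonov–Regev algorithm is therefore optimal.

**6. Concluding remarks.**

1. The proofs use only that $h(w)$ is Boolean and that nonzero integers have modulus at least one. In the $\ell_\kappa$ norm, $1\le\kappa<\infty$, they give the same lattice results with $1/2$ and $1/4$ replaced by $1/\kappa$ and $1/(2\kappa)$.

2. Randomness enters Theorem 2 only through the isolation of one satisfying assignment. We do not obtain the theorem from $\mathrm P\ne\mathrm{NP}$ alone.

3. The gaps needed by cryptosystems based on uSVP are larger than those treated here. The results do not base cryptography on NP-hardness.

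## APPENDIX A: PROOFS FOR SECTION 3

Fix an integer $C\ge50$. Let $s$ be an even integer, sufficiently large in terms of $C$, and let $p$ be a prime with $s^C\le p\le2s^C$. Put

$$
D=\lfloor p/s^{20}\rfloor,\qquad K_*=D^{s-1},\qquad \delta=s^{-4}.
$$

Then $D^2>p$ and $\log_2K_*\le s^2$. The symbol $\mathbb E_x$ denotes the average over $x\in\mathbb F$.

For a polynomial $f(\tau)$ with coefficients in a finite-dimensional space over $\mathbb F$, let

$$
J_xf=(f(x),f'(x),\dots,f^{(s-1)}(x)).
$$

Since $s<p$, we have $J_xf=0$ exactly when $(\tau-x)^s$ divides $f$.

LEMMA 1. *Let $\nu$ be a weighting of such polynomials of degree less than $s^{12}$, with $|\nu|\le K_*$. Then $\mathbb E_x|(J_x)_*\nu|\ge(1-\delta)|\nu|$.*

PROOF. Let $S$ be the set of occupied polynomials, which we may assume nonempty. We assign to each $f\in S$ at most $\delta p/2$ *bad* points, so that $J_xf\ne J_xg$ whenever $f\ne g$ and $x$ is bad for neither. This gives $\mathbb E_x|J_xS|\ge(1-\delta/2)|S|$. At least $2|J_xS|-|S|$ elements of $J_xS$ have a single preimage in $S$, and these remain occupied. The lemma will follow.

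*Scalar coefficients.* There are at most $pK_*<D^{s+1}$ points $(x,J_xf)$ with $x\in\mathbb F$ and $f\in S$. Hence some nonzero polynomial $Q_0(\tau,z_0,\dots,z_{s-1})$, of degree less than $D$ in each variable, vanishes at all of them. Write

$$
Q[f]=Q(\tau,f,f',\dots,f^{(s-1)}).
$$

For $f\in S$, the polynomial $Q_0[f]$ has degree at most $2Ds^{13}<p$ and vanishes on $\mathbb F$, so it is zero.

As long as $Q_l$ involves one of the $z_j$, let $Q_{l+1}=\partial Q_l/\partial z_j$, where $j$ is the largest index that occurs. Each $Q_l$ is nonzero because $D<p$. The sequence ends with a polynomial in $\tau$ alone. Let $l(f)\ge1$ be the first index with $Q_l[f]\ne0$, and declare the roots of $Q_{l(f)}[f]$ bad for $f$. There are at most $2Ds^{13}$ of them.

Suppose that $x$ is bad for neither $f$ nor $g$, and that $J_xf=J_xg$. The number $l(f)$ is the first index with $Q_l(x,J_xf)\ne0$, and likewise for $g$. Hence $l(f)=l(g)=l$. Let $z_j$ be the highest variable in $Q_{l-1}$. Differentiating $Q_{l-1}[f]=0$ a total of $r\ge1$ times gives

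$$
Q_l[f]\,f^{(j+r)}+P_r(\tau,f,\dots,f^{(j+r-1)})=0,
$$

where the polynomial $P_r$ does not depend on $f$. The same identity holds for $g$, and $Q_l[f](x)=Q_l[g](x)\ne0$. By induction, all derivatives of $f$ and $g$ agree at $x$. Their degrees are less than $p$, so $f=g$.

*Vector coefficients.* We show by induction on the number of components that $3Ds^{13}\log_2|S|$ bad points suffice. With no components, $|S|=1$ and none are needed.

Group the elements of $S$ by their first component, and apply the induction hypothesis to the remaining components within each group. Let $f_*$ be the first component of a largest group. To an element with first component $f_1\ne f_*$, assign also the roots of $f_1-f_*$ and the scalar bad points of $f_1$ relative to the set of all first components. This separates different groups. It adds at most $3Ds^{13}$ points, and only in groups of size at most $|S|/2$, so the induction is complete.

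Finally, $3Ds^{13}\log_2K_*\le3ps^{-5}\le\delta p/2$. $\square$

We say that a family $(X_x)_{x\in\mathbb F}$ of subspaces of a space $E$ *resolves* a subspace $U$ if

$$
\mathbb E_x|H_{U+X_x}\mu|\ge(1-\delta)|\mu| \tag{3}
$$

for all weightings $\mu$ of $E/U$ with $|\mu|\le K_*$. In particular, such a $\mu$ is zero if every $H_{U+X_x}\mu$ is zero. By Lemma 1, the following condition is sufficient.

(R) There is a linear map $\Psi$ from $E$ to polynomials of degree less than $s^{12}$, with kernel $U$, such that $J_x\Psi$ vanishes on $X_x$ for every $x$.

Indeed, $\Psi$ is then injective on $E/U$, and $J_x\Psi$ factors through $E/(U+X_x)$.

A *grid* in $E$ consists of three families $(X_x)$, $(Y_y)$, $(Z_z)$, each indexed by $\mathbb F$, with two properties.

(G1) Each family resolves $\{0\}$, every member of the other two families, and every sum of one member from each of those two.

(G2) Let $x_1,\dots,x_s$ be distinct, and let $u_i$ be a cell of $X_{x_i}$. There is a point $w\in E$ such that, for every $y\notin\{x_1,\dots,x_s\}$, any cell of $Y_y$ meeting all the $u_i$ contains $w$.

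The *grid frame* contains all sums of one, two or three members taken from different families. Each sum is paired with the sums obtained by adding one further term. If $(X_x)$ resolves $U$, we may *attach* $U$. This means adding $U$ and all $U+X_x$, together with the pairs $(U,U+X_x)$ and $(X_x,U+X_x)$.

LEMMA 2. *Let $K\le K_*/4$. Every $K$-sparse array on a grid frame, with any subspaces attached, equals $H\nu$ for a weighting $\nu$ of $E$ with $|\nu|\le2K$.*

PROOF. STEP 1. Consider a nonzero $3K$-sparse array $\mu$ on the grid frame alone. Let $M>0$ be the largest size of an accumulator in the three families. It is attained at some member $U$ of one family.

Apply (3) to $U$ and a second family. Merging cannot increase size, so by (2) the accumulators of that second family have average size at least $(1-\delta)M$. Two more applications of (3), starting from that family, give

$$
\mathbb E_{x,y,z}\,\Delta_{xyz}\le3\delta M,\qquad\text{where }\Delta_{xyz}=M-|\mu_{X_x+Y_y+Z_z}|. \tag{4}
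$$

Call an occupied cell of $X_x+Y_y+Z_z$ *simple* if it contains exactly one occupied cell of each of $X_x$, $Y_y$ and $Z_z$. Every occupied cell of the sum contains at least one of each. For each of the three subspaces, at most $\Delta_{xyz}$ of them contain more than one. Hence at least $M-4\Delta_{xyz}$ cells are simple.

The three occupied cells inside a simple cell have equal weights. They also meet pairwise. For example, by (2) the simple cell contains exactly one occupied cell of $X_x+Y_y$. That cell contains the occupied cells of both $X_x$ and $Y_y$, and two such cosets must intersect.

STEP 2. By (4), there are a value $z$ and an occupied cell $c$ of $Z_z$ that lies in a simple cell for at least a fraction $1-12\delta$ of the pairs $(x,y)$. Call these pairs *good*, and let $\alpha$ be the weight of $c$.

For a good pair, the occupied cell of $X_x$ in that simple cell is the only occupied cell of $X_x$ meeting $c$. It therefore depends only on $x$, and we call it $u_x$. Define $v_y$ in the same way. For good $(x,y)$, the cells $u_x$ and $v_y$ meet and have weight $\alpha$.

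Choose the $s$ values $x_1,\dots,x_s$ that occur in the most good pairs. At least

$$
(1-12\delta s)p-s\ge3p/4
$$

values $y\notin\{x_1,\dots,x_s\}$ form a good pair with every $x_i$. By (G2), the corresponding cells $v_y$ have a common point $w$.

Subtract from $\mu$ the HT of the point $w$ with weight $\alpha$. At least $3p/4$ of the accumulators $\mu_{Y_y}$ lose an occupied cell, and each of the others gains at most one. Thus $\sum_y|\mu_{Y_y}|$ decreases by at least $p/2$.

STEP 3. Start from the given array, and repeat Steps 1 and 2 while the remainder on the grid frame is nonzero. The sum is initially at most $pK$, so there are at most $2K$ subtractions. In particular, the remainder stays $3K$-sparse throughout. The subtracted points form a weighting $\nu$, with $|\nu|\le2K$, that reproduces the array on the grid frame.

If $U$ is attached, then $\mu_U-H_U\nu$ has size at most $3K$ and merges to zero in every direction $U+X_x$. It vanishes by (3). $\square$

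We call a linear map $\pi:W\to E$ a *chart*. A frame in $E$ is *pulled back* by replacing each subspace $U$ with $\pi^{-1}U$, which does not increase codimension. The injections $W/\pi^{-1}U\to E/U$ commute with merging. So an array on the pulled-back frame, extended by zero, is an array on the frame in $E$.

When Lemma 2 applies to this array, we denote the resulting weighting of $E$ by $\nu_\pi$. If $\nu_\pi=\pi_*\nu$, then the array on the pulled-back frame is $H\nu$.

A frame $\mathcal F'$ in $W$ *refines* a frame $\mathcal F$ if the following two conditions hold.

- Every subspace of $\mathcal F$ of codimension at most $s+3$ belongs to $\mathcal F'$.
- For every $K\le K_*/4$ and every $K$-sparse array $\mu'$ on $\mathcal F'$, there is a $2K$-sparse array $\mu$ on $\mathcal F$ such that, for every weighting $\nu$ of $W$, $\mu=H\nu$ implies $\mu'=H\nu$.

The next two constructions do not depend on $q$. They take time polynomial in $|\mathcal F|$, $\dim W$, $b$ and $p$.

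LEMMA 3. *If $\mathcal F$ has width at most $b$, where $b\ge s^6$, then it has a refinement of width at most $6b/s$ and size at most $p^5|\mathcal F|$.*

PROOF. STEP 1: *The grid.* Let $E$ be the space of polynomials in $\tau_1,\tau_2,\tau_3$, of degree less than $s^2$ in each variable, with coefficients in $\mathbb F^{\lceil2b/s^6\rceil}$. Then $2b\le\dim E\le3b$. Let $X_x$, $Y_y$ and $Z_z$ consist of the elements divisible by $(\tau_1-x)^s$, $(\tau_2-y)^s$ and $(\tau_3-z)^s$, respectively. Each has codimension $(\dim E)/s$.

Decompose $E=\bigoplus_{0\le i<s^2}E_i$ according to the power of $\tau_2$, and write $f_i$ for the component of $f$ in $E_i$. Put

$$
Y_{y,i}=\{f\in Y_y:f_i=0\}.
$$

This subspace has codimension at most $6b/s$.

Regard $f$ as a polynomial in $\tau_1$. Each of $\{0\}$, $Y_y$, $Z_z$, $Y_y+Z_z$ and $Y_{y,i}$ is defined by requiring all coefficients to lie in one fixed subspace. Reducing the coefficients modulo that subspace gives a map satisfying (R) for $(X_x)$. By symmetry, (G1) holds.

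In (G2), the Chinese remainder theorem gives a common point $w$ of the cells $u_i$. Suppose that a cell $v$ of $Y_y$ meets them all. Then $v-w\in E/Y_y$ is a polynomial in $\tau_1$ of degree less than $s^2$ that is divisible by $\prod_i(\tau_1-x_i)^s$. It is zero, so $w\in v$.

Let $\mathcal G$ be the grid frame with all $Y_{y,i}$ attached. Its size is at most $p^4$ and its width at most $6b/s$.

STEP 2: *The new frame.* Let $E^-$ be the sum of the $E_i$ with $i<s^2/2$, and let $E^+$ be the sum of the others. Let $\sigma:E^-\to E^+$ be multiplication by $\tau_2^{s^2/2}$.

For each subspace $U$ of $\mathcal F$, choose a chart $\pi_U$ with kernel $U$ and image in $E^-$. If $U$ has codimension at most $s+3$, choose the image inside $E_0$. In that case $U=\pi_U^{-1}Y_{y,0}$.

For each pair $(U,U')$ of $\mathcal F$, and also for each pair $(U,U)$, choose a linear map $L:E\to\pi_{U'}(W)$ that vanishes on $E^+$ and satisfies $L\pi_U=\pi_{U'}$. Call a map *elementary* if it has the form $Tf=f+\psi(f_i)$ for some $i$ and some linear $\psi:E_i\to E$. Then $L$ is a product of at most $2s^2$ elementary maps, which perform the following operations one component at a time:

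1. Erase each component in $E^+$.
2. Replace each component $f_i$ in $E^-$ by $\sigma Lf_i$.
3. Replace each component $f_i$ in $E^+$ by $\sigma^{-1}f_i$.

The partial products give a chain of charts from $\pi_U$ to $\pi_{U'}$. Form $\mathcal F'$ by pulling back $\mathcal G$ along all the charts in all the chains. For consecutive charts $\pi$ and $T\pi$, where $T$ reads component $i$, add the pairs

$$
\bigl(\pi^{-1}Y_{y,i},\ (T\pi)^{-1}Y_y\bigr),\qquad y\in\mathbb F. \tag{5}
$$

These are inclusions because $T$ fixes $Y_{y,i}$ pointwise. The stated bounds on size and width hold, and the subspaces of codimension at most $s+3$ are retained.

STEP 3: *Decoding.* Given a $K$-sparse array $\mu'$ on $\mathcal F'$, Lemma 2 provides the weightings $\nu_\pi$. By (2) for the pairs (5), the weightings $T_*\nu_\pi$ and $\nu_{T\pi}$ have the same transform in every direction $Y_y$. Their difference has size at most $4K\le K_*$, and $(Y_y)$ resolves $\{0\}$. Hence $T_*\nu_\pi=\nu_{T\pi}$, and along each chain

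$$
L_*\nu_{\pi_U}=\nu_{\pi_{U'}}. \tag{6}
$$

For $U'=U$, this shows that $\nu_{\pi_U}$ is supported on $\pi_U(W)\cong W/U$. It thus defines an accumulator $\mu_U$ of size at most $2K$. For the pairs of $\mathcal F$, (6) is the relation (2).

Finally, suppose that $\mu=H\nu$. Then $\nu_{\pi_U}=(\pi_U)_*\nu$, and so $\nu_\pi=\pi_*\nu$ along every chain. Therefore $\mu'=H\nu$. $\square$

LEMMA 4. *Let $\mathcal F$ have width at most $b$, an integer with $s+5\le b\le s^6$, and put $e=\lfloor(b-s)/5\rfloor$. Then $\mathcal F$ has a refinement of width at most $b-e$ and size at most $p^5|\mathcal F|$.*

PROOF. Call a subspace *large* if its codimension exceeds $b-e$. Note that $b-e\ge s+4e\ge s+4$.

STEP 1: *The grid.* Let $U$ be a large subspace of $\mathcal F$, of codimension $r$. Identify $W/U$ with the space $E$ of scalar polynomials of degree less than $r$. Let $X_x=Y_x=Z_x$ be the $e$-dimensional space of multiples of $(\tau-x)^{r-e}$ in $E$.

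This family resolves every subspace $V$ of dimension $d\le2e$. To see this, take a basis $g_1,\dots,g_d$ of $V$ with distinct degrees, and let $\Psi f$ be the Wronskian of $g_1,\dots,g_d,f$. Nonzero polynomials with distinct degrees below $p$ have a nonzero Wronskian, because its leading coefficient is a nonzero multiple of the Vandermonde determinant of the degrees. Any $f\notin V$ can be reduced modulo $V$ to have a degree different from those of the $g_i$. Hence $\ker\Psi=V$.

The degree of $\Psi f$ is less than $r^2\le s^{12}$. For $f\in X_x$, the derivatives of order at most $2e$ are divisible by $(\tau-x)^{r-3e}$, and so is $\Psi f$. Since $r-3e\ge s$, condition (R) holds. In particular, (G1) holds.

Next, any four of the $X_x$ with distinct indices form a direct sum. Associate with a linear functional $\ell$ on $E$ the polynomial $\xi\mapsto\ell((\tau-\xi)^{r-1})$. Because $r<p$, this is a bijection onto the polynomials of degree less than $r$. The functional annihilates $X_x$ exactly when its polynomial is divisible by $(\xi-x)^e$. So the annihilator of the sum of four has dimension $r-4e$, as required.

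Now consider (G2), and let $y\notin\{x_1,\dots,x_s\}$. At most one cell of $X_y$ meets both $u_1$ and $u_2$, since

$$
(X_{x_1}+X_y)\cap(X_{x_2}+X_y)=X_y.
$$

If such a cell exists for at most one $y$, then (G2) is immediate. If it exists for two values $y$ and $y'$, then the difference of representatives of $u_1$ and $u_2$ lies in

$$
(X_{x_1}+X_{x_2}+X_y)\cap(X_{x_1}+X_{x_2}+X_{y'})=X_{x_1}+X_{x_2}.
$$

So there is a point $w\in u_1\cap u_2$. For each $y$, the only cell of $X_y$ meeting both $u_1$ and $u_2$ is then $w+X_y$. This proves (G2).

STEP 2: *The new frame.* Keep the subspaces of $\mathcal F$ that are not large, and the pairs between them. Replace each large $U$ by its grid frame, pulled back along $W\to W/U$.

Suppose that $U$ is large and that $V\supset U$ is not. To *tie* $U$ to $V$, choose $V'$ of codimension $b-e$ with $U\subset V'\subset V$. Attach $V'/U$ to the grid of $U$, which is allowed because its dimension is at most $e$, and add the pair $(V',V)$.

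Treat each pair $(U,U')$ of $\mathcal F$ with $U$ large as follows. If $U'$ is not large, tie $U$ to $U'$. Otherwise, tie $U$ to each of the $p$ pulled-back subspaces $Y_y$ in the grid of $U'$. The resulting frame has the stated width and size, and retains the subspaces of codimension at most $s+3$.

STEP 3: *Decoding.* Let $\mu'$ be a $K$-sparse array on the new frame. Set $\mu_U=\mu'_U$ when $U$ is not large. For large $U$, let $\mu_U$ be the weighting of $W/U$ given by Lemma 2. It reproduces $\mu'$ on the grid of $U$ and its attachments, and hence on every subspace tied to $U$.

This gives (2) for every pair in which $U'$ is not large. If both members are large, then $H_{U'}\mu_U-\mu_{U'}$ has size at most $4K$ and has zero transform in every direction $Y_y$ of the grid of $U'$. It vanishes by (G1). So $\mu$ is a $2K$-sparse array on $\mathcal F$. Every accumulator of $\mu'$ is obtained by merging one of $\mu$, and therefore $\mu=H\nu$ implies $\mu'=H\nu$. $\square$

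PROOF OF THEOREM 1. Take

$$
C=\lceil50/\eta\rceil,\qquad s=2\lceil C\log m/\log\log m\rceil,\qquad W=\mathbb F^m,\qquad P=p^s.
$$

The prime $p$ is found by direct search, and $P=m^{2C^2+o(1)}$. Adding tautological clauses if necessary, assume that every variable occurs in a clause. There are $O(m^3)$ clauses.

STEP 1: *The initial frame.* For $i\ge1$, a vector of length $s^{i+1}$ may be read as a polynomial of degree less than $s^2$ with coefficients in $\mathbb F^{s^{i-1}}$. Each $J_x$ maps it to a vector of length $s^i$.

Let $j=\lfloor\log m/\log s\rfloor$. Pad $w\in W$ with zeros to length $s^{j+1}$, and apply $j$ such maps in succession, with all choices of the points $x$. This gives a family $\Gamma$ of $p^j\le m^{C+o(1)}$ linear maps $W\to\mathbb F^s$. Applying Lemma 1 $j$ times, we find that

$$
|\nu|\le K_*\ \text{ and }\ g_*\nu=0\text{ for all }g\in\Gamma\qquad\Longrightarrow\qquad\nu=0. \tag{7}
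$$

For a clause $c$, let $w_c$ list the coordinates of $w$ that occur in it, and put

$$
T_{c,g}=\{w:w_c=0,\ g(w)=0\},\qquad g\in\Gamma.
$$

These subspaces have codimension at most $s+3$. Let $\mathcal F_0$ consist of $\{0\}$, the $T_{c,g}$, and the pairs $(\{0\},T_{c,g})$. Then $|\mathcal F_0|\le m^{C+3+o(1)}$. Every array on $\mathcal F_0$ is the HT of its accumulator at $\{0\}$.

STEP 2: *Refinement.* Apply Lemma 3 until the width is below $s^6$. This takes at most $1+\log m/\log(s/6)$ rounds and multiplies the size by at most $m^{5C+o(1)}$.

Then apply Lemma 4 until the width is at most $s+4$. Each round reduces $b-s$ by at least a tenth. So there are $O(\log s)$ rounds, and together they multiply the size by $m^{o(1)}$.

The total number $R$ of rounds is $o(\log m)$. The final frame $\mathcal F$ contains all the $T_{c,g}$. If $k$ is the number of its subspaces, then for large $m$

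$$
k\le|\mathcal F|\le m^{6C+3+o(1)}\le P^{4/C}.
$$

The number of cells is at most $kp^{s+4}$, which is at most $N:=p^{s+\lceil5s/C\rceil}$.

Put $K=K_*/2^{R+2}$. Since $D\ge p^{1-20/C}/2$, we have $K\ge P^{1-21/C}$ for large $m$. Consequently $k\le N^\eta$ and $K\ge N^{1-\eta}$. Also, $N\ge m$, and $N$ is polynomial in $m$.

Applying the definition of refinement $R$ times, we conclude that every $K$-sparse array on $\mathcal F$ equals $H\nu$ for some weighting $\nu$ of $W$ with $|\nu|\le K_*/4$.

STEP 3: *The equations.* Use one coordinate for each cell of $\mathcal F$, and add dummy coordinates to reach $N$. The rows of $A$ express three kinds of equations:

- the relations (2);
- the vanishing of the dummy coordinates;
- the vanishing of each cell of $T_{c,g}$ on which $w_c$ is not a Boolean assignment satisfying $c$.

For a satisfying assignment $w$, let $h(w)$ be the indicator of the $k$ cells containing $w$. This proves (a).

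Let $x$ be as in (b). Modulo $q$ it is a $K$-sparse array, so it equals $H\nu$ with $|\nu|\le K_*/4$. Fix a clause $c$ and a forbidden value $\beta$ of $w_c$. By the last group of equations, the restriction of $\nu$ to $\{w:w_c=\beta\}$ has zero image under every $g\in\Gamma$. It vanishes by (7). Thus $\nu$ is supported on satisfying assignments, and $x\equiv\sum_w\nu(w)h(w)$. $\square$

PROOF OF THEOREM 2. Suppose first that the formula has at most one satisfying assignment. Formulas with boundedly many variables can be decided directly. Otherwise, apply Theorem 1 with $\eta=\varepsilon$, and let

$$
\Lambda=\{x\in\mathbb Z^N:Ax\equiv0\pmod N\}.
$$

This lattice has full rank, and a basis can be computed in polynomial time using the Hermite normal form [Kannan and Bachem (1979)].

A vector $x\in\Lambda$ with $\|x\|^2\le N^{1-\eta}$ has at most $N^{1-\eta}$ nonzero entries, each of modulus less than $N/2$. By (b) with $q=N$, such a vector is zero if the formula is unsatisfiable. If $w$ is the unique satisfying assignment, it is an integer multiple of $h(w)$.

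(i) In the satisfiable case, $\lambda_1=\sqrt k\le N^{\eta/2}$ and $\lambda_2>N^{(1-\eta)/2}$. So $\Lambda$ is $N^{1/2-\varepsilon}$-unique. Run the search algorithm for its allotted time, and accept if it returns a nonzero vector of $\Lambda$ of squared length at most $k$. In the unsatisfiable case no such vector exists.

(ii) Let $\rho=\lceil N^{1/4}\rceil$. Consider the orthogonal sum $\Lambda\oplus\rho\mathbb Z$, of dimension $n=N+1$, with threshold $\rho-1$. In the satisfiable case, $\lambda_1=\sqrt k\le\rho-1$ and $\lambda_2=\rho$. In the unsatisfiable case, $\lambda_1=\rho$ and $\lambda_2>N^{(1-\eta)/2}$. In both cases, for large $N$,

$$
\lambda_2/\lambda_1\ge\tfrac12N^{1/4-\eta/2}\ge n^{1/4-\varepsilon}.
$$

For arbitrary formulas we use the theorem of Valiant and Vazirani (1986). It gives a randomized polynomial-time map on formulas that preserves unsatisfiability, and that sends a satisfiable formula to a uniquely satisfiable one with at least inverse polynomial probability.

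Apply this map polynomially many times, run the above test on each output, and accept if any run accepts. If the lattice algorithm is randomized, first reduce the error of the test by repetition. This places satisfiability in BPP, which implies $\mathrm{NP}=\mathrm{RP}$ by self-reducibility. $\square$

## APPENDIX B: PROOFS FOR SECTION 5

PROOF OF PROPOSITION 1. Let $\Pi:W\to W$ set the coordinates outside $I$ to zero. In the proof of Theorem 1, add to $\mathcal F_0$ the subspaces $T_g=\ker(g\Pi)$, $g\in\Gamma$, each paired with $\{0\}$. They have codimension at most $s$, so they belong to the final frame. The estimates are unchanged.

Let $B$ select the cells of the $T_g$. For $f\in\{0,1\}^I$, let $\nu_f$ be the unit weight at the point of $W$ obtained by extending $f$ with zeros. Let $t(f)$ list the accumulators $H_{T_g}\nu_f$ as $0/1$ vectors. Then (c) is immediate.

In (d), we have $x\equiv H\nu$, where $\nu$ is supported on satisfying assignments and $|\nu|\le K_*/4$. The condition on $Bx$ says that $g_*(\Pi_*\nu-\nu_f)=0$ for all $g\in\Gamma$. By (7), $\Pi_*\nu=\nu_f$. Hence some point $w$ occupied by $\nu$ has $w_I=f$. $\square$

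PROOF OF THEOREM 3. By the Cook–Levin theorem, for each length $l$ there is a formula $\Phi_l$ of polynomial size, with a set $I$ of $l$ variables, having the following property. A string $f\in\{0,1\}^I$ extends to a satisfying assignment of $\Phi_l$ exactly when $f$ encodes a satisfiable formula.

Apply Proposition 1 to $\Phi_l$ with $\eta=\varepsilon/2$, and let

$$
\Lambda_l=\{x\in\mathbb Z^N:Ax\equiv0,\ Bx\equiv0\pmod2\}.
$$

This lattice depends only on $l$. Given $f$, find by Gaussian elimination a vector $y\in\{0,1\}^N$ with $Ay\equiv0$ and $By\equiv t(f)\pmod2$. If there is none, reject, which is correct by (a) and (c).

If $f$ encodes a satisfiable formula, then $y-h(w)\in\Lambda_l$ for some $w$. Hence

$$
\operatorname{dist}(y,\Lambda_l)^2\le k\le N^\eta.
$$

Otherwise, (d) shows that every vector of $y+\Lambda_l$ has more than $N^{1-\eta}$ nonzero entries. Hence

$$
\operatorname{dist}(y,\Lambda_l)^2>N^{1-\eta}.
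$$

For large $N$, an algorithm with $\gamma=N^{1/2-\varepsilon}$ and $d=\lceil\sqrt k\rceil$ distinguishes the two cases. Taking the preprocessing of $\Lambda_l$ as advice, we obtain $\mathrm{NP}\subset\mathrm{P/poly}$.

For the binary code $\Lambda_l/2\mathbb Z^N$, the Hamming distance from $y$ is at most $k$ in the first case and exceeds $N^{1-\eta}\ge N^{1-\varepsilon}k$ in the second. The same conclusion follows. $\square$
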